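\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\begin{document}

\title[Outlying spheres without Schwarzschild asymptotics]{Outlying stable constant mean curvature spheres without Schwarzschild asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We consider asymptotically flat three-manifolds, of any decay rate $\tau>1/2$, whose Ricci tensor has a homogeneous leading term $E$. Under a monotonicity and decay condition on the scalar curvature, we show that outlying stable constant mean curvature spheres can escape to infinity only if $E$ vanishes on the cone which they subtend. This condition on $E$ is sharp for every opening angle. As a consequence, the global uniqueness of large stable constant mean curvature spheres, previously known for manifolds asymptotic to Schwarzschild, holds for an open and dense set of leading terms.
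\end{abstract}
\maketitle

\section{Introduction}

In this paper, we study stable constant mean curvature spheres which leave every compact subset of an initial data set together with the regions they bound. We show that their existence is governed by the zero set of the leading term of the Ricci tensor.

G.~Huisken and S.-T.~Yau \cite{HY} constructed a canonical foliation by stable constant mean curvature spheres in every end that is asymptotic to Schwarzschild with positive mass. J.~Qing and G.~Tian \cite{QT} proved that its leaves are the only such spheres which enclose a large ball. This part of the theory no longer depends on the Schwarzschild background. By work of L.-H.~Huang \cite{Huang}, S.~Ma \cite{Ma}, C.~Nerz \cite{Nerz}, and M.~Eichmair and T.~Koerber \cite{EK2}, it extends to all asymptotically flat three-manifolds with nonnegative scalar curvature and positive mass.

Less is known about spheres which do not enclose the center. Let $\Sigma$ be a connected closed embedded surface in the chart at infinity, let $H_\Sigma$ be its mean curvature, and let $\rho_\Sigma=\min_\Sigma|x|$. We call $\Sigma$ outlying if the compact region it bounds does not contain the origin. Stability always refers to volume-preserving variations. After passing to a subsequence, any sequence of outlying stable constant mean curvature surfaces that diverges to infinity satisfies
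\begin{equation}\label{sequence}
\rho_{\Sigma^{(n)}}\to\infty \quad\text{and}\quad H_{\Sigma^{(n)}}\,\rho_{\Sigma^{(n)}}\to 2a\in[0,\infty].
\end{equation}
S.~Brendle and M.~Eichmair \cite{BE} considered metrics of the form $(1+|x|^{-1})^4\,\delta+T+o(|x|^{-2})$ with $T$ homogeneous of degree $-2$. They proved that sequences with $0<a<\infty$ can occur, but not if the scalar curvature satisfies $R\geq -o(|x|^{-4})$. O.~Chodosh and M.~Eichmair \cite{CE1} replaced the homogeneity of $T$ by the radial monotonicity of $|x|^2R$, and showed that $R\geq0$ alone does not suffice. The case $a=\infty$ was treated in \cite{CE1,EK1}, and the case $a=0$ in \cite{CE2}. All these results assume that the metric agrees with Schwarzschild up to $O(|x|^{-2})$. Some assumption is needed, because A.~Carlotto and R.~Schoen \cite{CS} have found scalar-flat metrics of positive mass which are Euclidean on a half-space.

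We allow an arbitrary leading term. Throughout, $\tau\in(1/2,1]$ and $g$ is a smooth metric near infinity in $\mathbb{R}^3$ with integrable scalar curvature such that
\begin{equation}\label{asymptotics}
\begin{aligned}
\partial_I(g_{ij}-\delta_{ij})&=O(|x|^{-\tau-|I|}) &&\text{for } |I|\leq4,\\
\partial_I(\Ric_{ij}-E_{ij})&=o(|x|^{-2-\tau-|I|}) &&\text{for } |I|\leq2.
\end{aligned}
\end{equation}
Here, the components of $E$ are $C^2$ functions on $\mathbb{R}^3\setminus\{0\}$ which are homogeneous of degree $-2-\tau$. The integrability of $R$ and the Bianchi identity imply that $E$ is trace-free and divergence-free. The second line of (\ref{asymptotics}) holds whenever $g=\delta+h+o(|x|^{-\tau})$, with corresponding estimates for four derivatives, where $h$ is homogeneous of degree $-\tau$. In this case, $E$ is the linearized Ricci tensor $\Ric'(h)$.

For a unit vector $\omega$ and $a\in[0,\infty]$, we define
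\[\mathscr{C}(\omega,a)=\Big\{x\neq0:\ \angle(x,\omega)\leq\arcsin\frac{1}{1+a}\Big\}.\]
This is a half-space if $a=0$ and a ray if $a=\infty$.

\begin{theorem}\label{thm1}
Let $g$ be as in (\ref{asymptotics}), and let $\Sigma^{(n)}$ be outlying stable constant mean curvature surfaces satisfying (\ref{sequence}). Assume one of the following:
\begin{itemize}
\item[(i)] $0<a<\infty$ and $x^i\partial_i(|x|^2R)\leq o(|x|^{-2\tau})$.
\item[(ii)] $a=\infty$ and $x^i\partial_i(|x|^2R)\leq0$ near infinity.
\item[(iii)] $a=0$ and $-o(|x|^{-2-2\tau})\leq R\leq O(|x|^{-2-2\tau})$.
\end{itemize}
Then $E$ vanishes on $\mathscr{C}(\omega,a)$ for some unit vector $\omega$.
\end{theorem}

If $g$ is $C^4$-asymptotic to Schwarzschild with mass $m>0$, then $\tau=1$ and $E=m\,|x|^{-5}(|x|^2\delta-3\,x\otimes x)$ has no zeros. For the metrics of \cite{BE}, Euler's theorem shows that the inequality in (i) is equivalent to $R\geq-o(|x|^{-4})$. Thus, we recover the nonexistence theorem of \cite{BE} (with four derivatives of decay, as it is stated in \cite{CE1}). The three hypotheses on the scalar curvature all hold if
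\begin{equation}\label{scalar}
R=O(|x|^{-2-2\tau})\quad\text{and}\quad x^i\partial_i(|x|^2R)\leq0\ \text{ near infinity,}
\end{equation}
and in particular if $R=0$. Our second result shows that the conclusion of Theorem \ref{thm1} cannot be improved for any value of $a$.

\begin{theorem}\label{thm2}
Let $a\in[0,\infty]$. Let $h$ be a smooth symmetric two-tensor on $\mathbb{R}^3\setminus\{0\}$, homogeneous of degree $-\tau$, such that $E=\Ric'(h)$ is trace-free and vanishes on $\mathscr{C}(\omega,a)$. Then there is a metric on $\mathbb{R}^3$ satisfying (\ref{asymptotics}) and (\ref{scalar}) which admits outlying stable constant mean curvature spheres that satisfy (\ref{sequence}) and whose areas diverge. If $a<\infty$, the metric can be chosen scalar-flat near infinity.
\end{theorem}

Combining Theorem \ref{thm1} with \cite{EK2} and \cite{CCE}, we obtain a global uniqueness theorem. Recall that $(M,g)$ has horizon boundary if $\partial M$ is empty or minimal and contains every closed minimal surface.

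\begin{theorem}\label{thm3}
Let $(M,g)$ be a connected complete three-manifold with horizon boundary, nonnegative scalar curvature, and one end, on which (\ref{asymptotics}) and (\ref{scalar}) hold. Assume that $E$ has no zeros. Then every connected closed embedded stable constant mean curvature surface outside a suitable compact set is a leaf of the canonical foliation.

Assume in addition that there is no unit vector $\omega$ such that $E(\omega,\cdot\,)=0$ on $\omega^\perp\setminus\{0\}$. Then every connected closed embedded stable constant mean curvature surface in $M$ of sufficiently large area is a leaf.
\end{theorem}

For scalar-flat metrics that are $C^5$-asymptotic to Schwarzschild, this is Theorem 1.1 in \cite{CE2}. We show in Section \ref{global} that both conditions on $E$ are open and dense for every $\tau$. By Theorem \ref{thm2}, the first one is necessary in order to exclude outlying spheres in all ends with a given smooth leading term. We do not know whether the bound $R=O(|x|^{-2-2\tau})$, which is needed only for $a=0$, can be omitted from (\ref{scalar}). The examples with $a=\infty$ in Theorem \ref{thm2} are not scalar-flat.

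As in \cite{BE}, the proof for $a>0$ rests on the radial derivative of a reduced area functional. In \cite{BE} and \cite{CE1}, the term quadratic in the mass is computed explicitly and its sign is read off from the result. In place of this computation, we prove that the quadratic term for an arbitrary scalar-flat perturbation of a ball is $-\frac14Q(\Ric)$, where
\[Q(E)=\int_0^1(1-s^2)\,s^4\,q(E_s)\,ds\]
and $q(E_s)\geq0$ depends only on the values of $E$ on the concentric sphere of radius $s$. This is an infinitesimal form of the monotonicity of the Hawking mass due to R.~Geroch \cite{Geroch} and H.~Bray \cite{Bray}. If $E$ is homogeneous, the radial derivative of $-Q$ has the same form, with $1-s^2$ replaced by
\[(2\tau-1)+(3-2\tau)\,s^2.\]
This weight is positive on $[0,1]$ precisely when $\tau>1/2$. For $a=0$, we follow \cite{CE2} in playing the Christodoulou-Yau inequality against a Minkowski-type inequality. We compare total mean curvatures rather than Willmore energies, and this makes the form of the leading term irrelevant.

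\section{Lyapunov-Schmidt reduction and the Ricci tensor}

Let $B$ be the unit ball in $\mathbb{R}^3$ and $S=\partial B$. We denote by $\Lambda_0$ the constants and by $\Lambda_1$ the first spherical harmonics. Let $L=-\Delta_S-2$, and let $L^{-1}$ be its inverse on $\Lambda_1^\perp$, extended by zero on $\Lambda_1$. For a tensor $E$ on $B$, we write $E_s(y)=E(sy)$. We use the same symbol for a quadratic form and its polarization.

Let $E$ be a symmetric two-tensor defined along $S$. The divergence maps trace-free symmetric two-tensors on $S$ bijectively onto the orthogonal complement of the conformal Killing fields. Hence, there is a unique such tensor $\alpha$ for which $\dv_S\alpha-E(\nu,\cdot\,)^\top$ is conformal Killing. There is also a unique $v\perp\Lambda_0\oplus\Lambda_1$ with $Lv-E(\nu,\nu)\in\Lambda_0\oplus\Lambda_1$. We define
\[q(E)=\int_S\big(|\alpha|^2+2\,v\,Lv\big),\qquad Q(E)=\int_0^1(1-s^2)\,s^4\,q(E_s)\,ds.\]
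Clearly, $0\leq q(E)\leq C\|E\|^2_{L^2(S)}$ and $0\leq Q(E)\leq C\|E\|_{L^2(B)}^2$.

\begin{lemma}\label{rigidity}
Let $E\in C^1(\bar B)$ be trace-free and divergence-free. If $q(E_s)=0$ for all $s\in(0,1)$, then $E=0$.
\end{lemma}

\textbf{Proof.} The divergence theorem gives $\int_{\partial B_s}E(\nu,X)=0$ for every conformal Killing field $X$ of $\mathbb{R}^3$. Thus, $E(\nu,\nu)$ is orthogonal to $\Lambda_0\oplus\Lambda_1$, and $E(\nu,\cdot\,)^\top$ is orthogonal to the conformal Killing fields of $\partial B_s$. The assumption now implies that $E(y,\cdot\,)=0$ in $B$. It follows that $E$ is a tangential, trace-free, and divergence-free tensor on each sphere $\partial B_s$. Such a tensor is the real part of a holomorphic quadratic differential, so it vanishes. \\

Let $\sigma$ be a symmetric two-tensor near $\bar B$. We write the scalar curvature of $\delta+t\sigma$ as $t\,R'(\sigma)+t^2R''(\sigma)+O(t^3)$, and the mean curvature of $S$ in this metric as $2+t\,H'(\sigma)+O(t^2)$. Recall that $R'(\sigma)=\dv\dv\sigma-\Delta\tr\sigma$. Let $\mathscr{F}(\sigma,u)$ be the area of the graph $\{(1+u(y))\,y:y\in S\}$ minus twice the enclosed volume, both with respect to $\delta+\sigma$. Then
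\begin{equation}\label{taylor}
\begin{aligned}
\mathscr{F}(\sigma,u)&=\frac{4\pi}{3}+\Psi_1(\sigma)+\mathscr{B}(\sigma)+\int_S\Big(H'(\sigma)\,u+\frac12\,u\,Lu\Big)\\
&\quad+O\big((\|\sigma\|_{C^2}+\|u\|_{C^1})^3\big),
\end{aligned}
\end{equation}
where $\mathscr{B}$ is a bounded quadratic form on $C^0(\bar B)$ and
\begin{equation}\label{linear}
\Psi_1(\sigma)=\frac12\int_S\tr_S\sigma-\int_B\tr\sigma=-\frac14\int_B(1-|y|^2)\,R'(\sigma).
\end{equation}
The last equality follows by integrating by parts twice. Translating and dilating $S$, we obtain
\begin{equation}\label{moments}
\int_SH'(\sigma)\,\langle e,y\rangle=\Psi_1(D_e\sigma),\qquad\int_SH'(\sigma)+\int_B\tr\sigma=\Psi_1(2\sigma+D_y\sigma)
\end{equation}
for $e\in\mathbb{R}^3$. We put
\[u_\sigma=-L^{-1}H'(\sigma),\qquad\Psi_2(\sigma)=\mathscr{B}(\sigma)+\frac12\int_SH'(\sigma)\,u_\sigma.\]
Note that $\Psi_2$ is a bounded quadratic form on $C^1(\bar B)$. If $u\perp\Lambda_1$, the quadratic terms in (\ref{taylor}) add up to $\Psi_2(\sigma)+\frac12\int_S(u-u_\sigma)\,L(u-u_\sigma)$.

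The following identity is the main step in our argument.

\begin{proposition}\label{identity}
If $\sigma\in C^\infty(\bar B)$ and $R'(\sigma)=0$, then
\[-4\,\Psi_2(\sigma)=\int_B(1-|y|^2)\,R''(\sigma)+Q(\Ric'(\sigma)).\]
\end{proposition}

\textbf{Proof.} Let $E=\Ric'(\sigma)$. This tensor is trace-free and divergence-free. For $0<r\leq1$, we write $u_r=u_{\sigma_r}$. By (\ref{linear}) and (\ref{moments}), we have $\Psi_1(\sigma_r)=0$ and $H'(\sigma_r)\perp\Lambda_1$. In particular, $Lu_r+H'(\sigma_r)=0$.

Consider the surfaces $\Sigma_r=\{r\,(1+t\,u_r(y))\,y:y\in S\}$ in the metric $\delta+t\sigma$. For $r$ in a compact subinterval of $(0,1)$ and $t$ small, they form a foliation. Its lapse and mean curvature satisfy
\[N=1+t\,v+O(t^2),\qquad H=\frac2r+\eta,\qquad\eta=O(t^2).\]
All quantities are smooth in $(t,r,y)$, so the error terms may be differentiated. Let $\mathscr{A}(r)$ be the area of $\Sigma_r$, let $V(r)$ be the enclosed volume, and let $w(r)=\int_{\Sigma_r}\eta$. By scaling, the function $Z=r\mathscr{A}-2V$ satisfies
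\begin{equation}\label{Z}
Z(r)=r^3\,\mathscr{F}(t\sigma_r,tu_r)=\frac{4\pi}{3}\,r^3+t^2\,r^3\,\Psi_2(\sigma_r)+O(t^3).
\end{equation}
We now compute modulo $O(t^3)$. Since $V'=\int N$ and $\mathscr{A}'=\frac2r\,V'+w$, we have $Z'=\mathscr{A}+rw$ and
\begin{equation}\label{Z2}
\Big(\frac{Z'}{r}\Big)'=\frac{2V'-\mathscr{A}}{r^2}+w'+\frac wr.
\end{equation}
Let $A$ be the second fundamental form, $\mathring A$ its trace-free part, and $K$ the Gauss curvature. Along the normal flow,
\begin{equation}\label{evolution}
\begin{aligned}
\partial_rH&=-\Delta N-(|A|^2+\Ric(\nu,\nu))\,N\\
&=-\Delta N-\Big(\frac12\,(R+|\mathring A|^2)+\frac34\,H^2-K\Big)N.
\end{aligned}
\end{equation}
We divide by $N$ and integrate over $\Sigma_r$. Using that
\[\int\frac1N=2\mathscr{A}-V'+t^2\!\int v^2,\quad\int\frac{\partial_r\eta}{N}=w'-\frac{2w}{r},\quad\frac34\int H^2=\frac{3\mathscr{A}}{r^2}+\frac{3w}{r},\]
and the Gauss-Bonnet theorem, we find that the right-hand side of (\ref{Z2}) equals
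\[4\pi-\frac12\int_{\Sigma_r}(R+|\mathring A|^2)-t^2\int_{\partial B_r}\Big(|\nabla v|^2-\frac{2}{r^2}\,v^2\Big).\]
The terms of order $t$ in the first line of (\ref{evolution}) give $-\Delta v-2r^{-2}v=E(\nu,\nu)$ on $\partial B_r$. In particular, $v$ has mean zero, and its $\Lambda_1$ component does not contribute to the last integral. Writing $\mathring A=t\alpha+O(t^2)$, the Codazzi equations give $\dv\alpha=E(\nu,\cdot\,)^\top$ on $\partial B_r$. Hence, by (\ref{Z}), the function $z(r)=r^3\,\Psi_2(\sigma_r)$ satisfies
\[\Big(\frac{z'}{r}\Big)'=-\frac12\,\Big(\int_{\partial B_r}R''(\sigma)+r^4\,q(E_r)\Big)\]
on $(0,1)$. Since $r\mapsto\Psi_2(\sigma_r)$ is smooth on $[0,1]$, both $z$ and $z'/r$ vanish at $r=0$. The assertion follows by integrating twice. \\

For general $\sigma$, we define
\[\Xi(\sigma)=4\,\Psi_2(\sigma)+\int_B(1-|y|^2)\,R''(\sigma)+Q(\Ric'(\sigma)).\]

\begin{corollary}\label{cross}
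For $\sigma,\theta\in C^2(\bar B)$, we have
\[|\Xi(\sigma,\theta)|\leq C\,\big(\|\sigma\|_{C^2}\,\|R'(\theta)\|_{C^0}+\|\theta\|_{C^2}\,\|R'(\sigma)\|_{C^0}\big).\]
\end{corollary}

\textbf{Proof.} The form $\Xi$ is bounded on $W^{2,4}(B)\subset C^1(\bar B)$, so we may assume that $\sigma$ and $\theta$ are smooth. Solve $-2\Delta\phi=R'(\sigma)$ with $\phi=0$ on $S$, and let $\sigma^\circ=\sigma-\phi\,\delta$. Then $R'(\sigma^\circ)=0$ and $\|\sigma-\sigma^\circ\|_{W^{2,4}}\leq C\|R'(\sigma)\|_{L^4}$. Define $\theta^\circ$ in the same way. By Proposition \ref{identity} and polarization, $\Xi(\sigma^\circ,\theta^\circ)=0$. This implies the claim. \\

In the next two propositions, we fix $\varsigma>1$ and assume that $\|\sigma\|_{C^3(B_\varsigma)}\leq\varepsilon$ with $\varepsilon$ small. We denote by $\tilde R$ and $\widetilde{\Ric}$ the curvatures of $\delta+\sigma$. The constants depend only on $\varsigma$.

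\begin{proposition}\label{flux}
Suppose that $u\perp\Lambda_1$ is small in $C^1$ and that its graph has mean curvature $2$ with respect to $\delta+\sigma$. Then, for every $e\in\mathbb{R}^3$,
\[\bigg|\int_B(1-|y|^2)\,D_e\tilde R+2\,Q(\widetilde{\Ric},D_e\widetilde{\Ric})\bigg|\leq C\,|e|\,\varepsilon\,\big(\varepsilon^2+\|\tilde R\|_{C^1(B)}\big).\]
\end{proposition}

\textbf{Proof.} The mean curvature equation is quasilinear, so
\[|Lu+H'(\sigma)|\leq C\,(\varepsilon+\|u\|_{C^1})\,(\varepsilon+\|u\|_{C^1}+|\nabla^2u|).\]
Elliptic estimates give $\|u\|_{W^{2,4}}\leq C\varepsilon$, and then $\|u-u_\sigma\|_{L^2}\leq C\varepsilon^2$.

Let $|e|=1$ and $\theta=D_e\sigma$. The graph $\Sigma=\partial\Omega$ is a critical point of area minus twice the volume. Translating it in the direction $e$, we obtain
\[\frac12\int_\Sigma\tr_\Sigma\theta-\int_\Omega\tr\theta=0,\]
where the traces and measures are those of $\delta+\sigma$. The left-hand side is the derivative of $\mathscr{F}(\cdot\,,u)$ at $\sigma$ in the direction $\theta$. We expand it to first order in $(\sigma,u)$. Since $\|\theta\|_{C^2}\leq\varepsilon$, this gives
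\begin{align*}
0&=\Psi_1(\theta)+2\,\mathscr{B}(\sigma,\theta)+\int_SH'(\theta)\,u+O(\varepsilon^3)\\
&=\Psi_1(\theta)+2\,\Psi_2(\sigma,\theta)+O(\varepsilon^3).
\end{align*}
Next, we have $D_e\tilde R=R'(\theta)+2R''(\sigma,\theta)+O(\varepsilon^3)$. Moreover, $\tilde R-R'(\sigma)$ and $\widetilde{\Ric}-\Ric'(\sigma)$ are $O(\varepsilon^2)$ in $C^1$. The assertion now follows from (\ref{linear}) and Corollary \ref{cross}. \\

\begin{proposition}\label{area}
Consider the functions $u\perp\Lambda_1$ in a fixed small neighborhood of $0$ in $C^{2,1/2}(S)$ whose graphs enclose volume $4\pi/3$ with respect to $\delta+\sigma$. Exactly one of these graphs has least area. It depends continuously on $\sigma$, and its area is
\[4\pi-\frac14\int_B(1-|y|^2)\,\tilde R-\frac14\,Q(\widetilde{\Ric})+O\big(\varepsilon\,(\varepsilon^2+\|\tilde R\|_{C^1(B)})\big).\]
\end{proposition}

\textbf{Proof.} The implicit function theorem gives a unique constrained critical point $u$, and $\|u\|_{C^{2,1/2}}\leq C\varepsilon$. It is the minimizer because $L$ is positive definite on $(\Lambda_0\oplus\Lambda_1)^\perp$. By the Euler-Lagrange equation, $Lu+H'(\sigma)$ lies in $\Lambda_0\oplus\Lambda_1$ up to $O(\varepsilon^2)$. Hence, $u-u_\sigma=c+O(\varepsilon^2)$ in $C^1$ for a constant $c$. The volume constraint gives $\int_Su=-\frac12\int_B\tr\sigma+O(\varepsilon^2)$, while $\int_Su_\sigma=\frac12\int_SH'(\sigma)$. By (\ref{moments}) and (\ref{linear}), we conclude that $c=O(\varepsilon^2+\|\tilde R\|_{C^1})$. The expansion follows from (\ref{taylor}), (\ref{linear}), and Corollary \ref{cross}. \\

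As an illustration, let $E$ be the leading term of the Ricci tensor of Schwarzschild with mass $2$, and let $|\xi|>1$. A decomposition into spherical harmonics gives
\[-\frac14\,Q(E(\xi+\cdot\,))=-16\pi\sum_{l\geq2}\frac{l\,(l-1)}{(l+2)(2l+1)(2l+3)}\,|\xi|^{-2l-2}.\]
This is the power series of the function $2\pi F(\xi)$ of \cite{BE} for $T=0$.

\section{Proof of Theorem \ref{thm1} for $a>0$}\label{positive}

We drop the index $n$ and let $\lambda=2/H_\Sigma$. Complete stable immersions into $\mathbb{R}^3$ with mean curvature $2$ are unit spheres, and stable surfaces with bounded mean curvature have bounded second fundamental form; see \cite[Lemma 2.1 and Proposition 2.2]{EM} and the references there. As in \cite[Section 4]{BE} and \cite[Section 2]{CE2}, it follows that there are points $p$ such that $\lambda^{-1}(\Sigma-p)\to S$ in $C^2$. We put
\[d=|p|,\qquad\mu=\lambda/d,\qquad\varepsilon=\mu^2\,d^{-\tau}.\]
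Since $\Sigma$ is outlying, $\mu\to\bar\mu=1/(1+a)<1$. We may assume that $p/d\to\omega$. Fix $\varsigma>1$ with $\varsigma^2\bar\mu<1$.

Let $\Gamma_p$ denote the Christoffel symbols of $g$ at $p$, and define
\begin{equation}\label{chart}
\Theta_p(y)=p+\lambda\,g(p)^{-1/2}y-\frac{\lambda^2}{2}\,\Gamma_p\big(g(p)^{-1/2}y,\,g(p)^{-1/2}y\big).
\end{equation}
The metric $\lambda^{-2}\Theta_p^*g=\delta+\sigma$ satisfies $\sigma(0)=0$ and $D\sigma(0)=0$. On $B_{\varsigma^2}$, we have
\begin{equation}\label{chart2}
\lambda^{-1}D\Theta_p=\mathrm{id}+O(d^{-\tau}),\qquad\lambda^{-1}D^2\Theta_p=O(\mu\,d^{-\tau}),
\end{equation}
and therefore $\|\sigma\|_{C^3}=O(\varepsilon)$. We compose $\Theta_p$ with a translation by $o(1)$ so that the preimage of $\Sigma$ becomes the graph of a function $u\perp\Lambda_1$, and call the resulting map $\Theta$. Then Proposition \ref{flux} applies.

Let $X=(D\Theta)^{-1}\Theta$ be the pull-back of the vector field $x^i\partial_i$, and let $\xi=X(0)$. By (\ref{chart2}), we have $\mu\,\xi\to\omega$ and $X=\xi+y+O(d^{-\tau})$ on $B$. Since $|\xi|\,\varepsilon=O(d^{-\tau})$, Proposition \ref{flux} with $e=\xi$ gives
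\begin{equation}\label{balance}
\int_B(1-|y|^2)\,D_\xi\tilde R+2\,Q(\widetilde{\Ric},D_\xi\widetilde{\Ric})=o(\varepsilon^2)+O\big(d^{-\tau}\|\tilde R\|_{C^1(B)}\big).
\end{equation}

We begin with the scalar curvature. Integrating the hypothesis along rays from infinity, we obtain $R\geq-o(|x|^{-2-2\tau})$ in case (i) and $R\geq0$ near infinity in case (ii). In either case, the function $\tilde R=\lambda^2R\circ\Theta$ satisfies
\begin{equation}\label{signs}
\tilde R\geq-o(\varepsilon^2),\qquad D_X\tilde R+2\tilde R\leq o(\varepsilon^2).
\end{equation}
The integration along rays in \cite[Section 2]{CE1} can be cast in the following form. Define
\[\psi=(1-|y|^2)\,\frac{\langle\xi,\xi+y\rangle}{|\xi+y|^2},\qquad\varpi=\frac{2\,|\xi\times y|^2}{|\xi+y|^2}.\]
These functions are nonnegative and uniformly bounded on $B$, and a direct computation gives $-D_{\xi+y}\psi-\psi=2\,\langle\xi,y\rangle+\varpi$. Integrating by parts, we find
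\begin{equation}\label{rays}
\int_B(1-|y|^2)\,D_\xi\tilde R=\int_B\psi\,(D_{\xi+y}\tilde R+2\tilde R)-\int_B\varpi\,\tilde R.
\end{equation}
Let $J=\int_B\varpi\,|\tilde R|$. Since $E$ is trace-free, (\ref{asymptotics}) and (\ref{chart2}) imply that $D^2\tilde R=o(\mu^2\varepsilon)$. Thus, $\tilde R$ is an affine function up to an error $o(\mu^2\varepsilon)$ in $C^1$. Since $\varpi\geq\frac12\,|\xi\times y|^2/|\xi|^2$ and all norms on the space of affine functions are equivalent, we obtain $\|\tilde R\|_{C^1(B)}\leq CJ+o(\mu^2\varepsilon)$. Consequently,
\[d^{-\tau}\,\|\tilde R\|_{C^1(B)}\leq o(1)\,J+o(\varepsilon^2).\]
This bounds the last term in (\ref{balance}), as well as the error caused by replacing $\xi+y$ with $X$ in (\ref{rays}). Using (\ref{signs}), we conclude that
\begin{equation}\label{lower}
2\,Q(\widetilde{\Ric},D_\xi\widetilde{\Ric})\geq(1-o(1))\,J-o(\varepsilon^2)\geq-o(\varepsilon^2).
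\end{equation}

We now pass to the limit. Let $\hat E(y)=E(\omega+\bar\mu y)$. By (\ref{asymptotics}), (\ref{chart2}), and Euler's theorem, we have
\[\varepsilon^{-1}\widetilde{\Ric}\to\hat E,\qquad\varepsilon^{-1}D_\xi\widetilde{\Ric}\to(D_\omega E)(\omega+\bar\mu y)=-(2+\tau)\,\hat E-D_y\hat E\]
uniformly on $\bar B$. Moreover,
\[2\,Q(\hat E,D_y\hat E)=\int_0^1(1-s^2)\,s^5\,\frac{d}{ds}\,q(\hat E_s)\,ds=-\int_0^1(5-7s^2)\,s^4\,q(\hat E_s)\,ds.\]
Therefore, (\ref{lower}) implies that
\[\int_0^1\big((2\tau-1)+(3-2\tau)\,s^2\big)\,s^4\,q(\hat E_s)\,ds\leq0.\]
It follows that $q(\hat E_s)=0$ for all $s\in(0,1)$. By Lemma \ref{rigidity}, $\hat E=0$ on $\bar B$. Since $E$ is homogeneous, it vanishes on $\mathscr{C}(\omega,a)$.

\section{Proof of Theorem \ref{thm1} for $a=0$}

We again drop the index $n$, and write $\rho=\rho_\Sigma$, $H=H_\Sigma$, and $\sigma=g-\delta$. Let $\Omega$ be the region bounded by $\Sigma$. Euclidean quantities carry a bar. We define $\lambda$ and $\bar\lambda$ so that the areas of $\Sigma$ with respect to $g$ and $\delta$ are $4\pi\lambda^2$ and $4\pi\bar\lambda^2$, and we put
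\[\kappa=\rho^{-\tau},\qquad W=\|\mathring A\|_{L^2(\Sigma)}.\]
The maximum principle gives $H\max_\Sigma|x|\geq1$, so $\max_\Sigma|x|/\rho\to\infty$. By the monotonicity formula, the areas diverge. In this situation, it is shown in \cite[Section 2]{CE2}, for all $C^2$-asymptotically flat metrics of rate greater than $1/2$, that $\Sigma$ is a sphere and that
\begin{equation}\label{apriori}
|x|\,|A|\leq C,\qquad\text{area}(\Sigma\cap B_r)\leq C\,r^2\ \text{ for all } r.
\end{equation}
In particular, $\int_\Sigma|x|^{-\gamma}\leq C\rho^{2-\gamma}$ for $\gamma>2$. The inequality of D.~Christodoulou and S.-T.~Yau \cite{CY} states that $\frac23\int_\Sigma(R+|\mathring A|^2)\leq16\pi-\int_\Sigma H^2$. Using (iii), we obtain
\begin{equation}\label{CY}
\frac23\,W^2\leq4\pi\,(4-\lambda^2H^2)+o(\kappa^2).
\end{equation}
On the other hand, the Gauss equation and the Gauss-Bonnet theorem give $4\pi\lambda^2H^2=16\pi+2W^2+O(\kappa)$. It follows that $W\to0$, $\lambda H\to2$, and $\rho/\lambda\to0$. By (\ref{apriori}), we have $|x|\leq C\lambda$ on $\Sigma$. Hence, $\int_\Sigma|x|^{-1}\leq C\lambda$ and
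\begin{equation}\label{sigma}
\int_\Sigma|\sigma|^2\leq C\,\lambda\,\rho\,\kappa^2.
\end{equation}
For abbreviation, let $\Upsilon=(\rho/\lambda)^{1/2}\,\kappa\,(W+\kappa)$.

\begin{lemma}\label{comparison}
We have $\int_\Sigma\bar H\,d\bar\mu=4\pi\bar\lambda\,\lambda H+O(\lambda\Upsilon)$.
\end{lemma}

\textbf{Proof.} Let $g_t=\delta+t\sigma$ for $t\in[0,1]$. We denote its Einstein tensor by $G_t$ and the induced metric on $\Sigma$ by $\gamma_t$. The first variation of the Hilbert action with boundary term is
\[\frac{d}{dt}\Big(\int_\Omega R_t\,dv_t+2\int_\Sigma H_t\,d\mu_t\Big)=-\int_\Omega\langle G_t,\sigma\rangle\,dv_t+\int_\Sigma\langle H_t\gamma_t-A_t,\sigma\rangle\,d\mu_t.\]
Since $\Omega\subset\{|x|\geq\rho\}$ and $\tau>1/2$, both $\int_\Omega|G_t|\,|\sigma|$ and $\int_\Omega|R|$ are $O(\rho\kappa^2)$. By (\ref{apriori}), we have $|A_t-A|\leq C|x|^{-1-\tau}$, so that
\[H_t\gamma_t-A_t=\frac H2\,\gamma_t+O(|\mathring A|+|x|^{-1-\tau}).\]
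The first term contributes $H$ times the derivative of the area. By (\ref{sigma}), the second one contributes $O(\lambda\Upsilon)$. Integrating over $t$, we obtain
\[8\pi\lambda^2H-2\int_\Sigma\bar H\,d\bar\mu=4\pi\,(\lambda^2-\bar\lambda^2)\,H+O(\lambda\Upsilon).\]
Finally, $\lambda^2+\bar\lambda^2=2\lambda\bar\lambda+(\lambda-\bar\lambda)^2$, and $H\,(\lambda-\bar\lambda)^2\leq C\rho\kappa^2$ by (\ref{sigma}). \\

\begin{lemma}\label{minkowski}
We have $\int_\Sigma\bar H\,d\bar\mu\geq8\pi\bar\lambda-C\lambda\Upsilon$.
\end{lemma}

\textbf{Proof.} The Euclidean analogue $\bar W$ of $W$ satisfies $\bar W\leq C(W+\kappa)$. In particular, $\bar W\to0$. By the theorem of C.~De~Lellis and S.~M\"uller \cite[Theorem 1.1]{DM}, there are a point $z$ and a conformal parametrization $\phi:S\to\bar\lambda^{-1}(\Sigma-z)$ such that $\|\phi-\mathrm{id}\|_{W^{2,2}}\leq C\bar W$. Let $j$ be the Jacobian of $\phi$. Since $j\,\bar\nu$ is the cross product of the derivatives of $\phi$, the Sobolev embedding gives $\|j\bar\nu-y\|_{L^8(S)}\leq C\bar W$. The support function $f=\langle x-z,\bar\nu\rangle$ satisfies
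\[|1-f/\bar\lambda|\leq|\phi-\bar\nu|\leq|\phi-y|+2\,|j\bar\nu-y|.\]
By H\"older's inequality, $\|1-f/\bar\lambda\|_{L^4(\Sigma)}\leq C\lambda^{1/2}\,\bar W$.

Minkowski's formula gives $\int_\Sigma\bar Hf\,d\bar\mu=8\pi\bar\lambda^2$, and the isoperimetric inequality gives $\int_\Sigma(\bar\lambda-f)\,d\bar\mu\geq0$. As $H$ is a positive constant, we conclude that
\[\int_\Sigma\bar H\,d\bar\mu\geq8\pi\bar\lambda+\int_\Sigma(\bar H-H)\,(1-f/\bar\lambda)\,d\bar\mu.\]
Since $|\bar H-H|\leq C|x|^{-1-\tau}$ and $\frac43(1+\tau)>2$, we have $\|\bar H-H\|_{L^{4/3}(\Sigma)}\leq C\rho^{1/2}\kappa$. The claim follows. \\

The two lemmas show that $\lambda H\geq2-C\Upsilon$. Inserting this into (\ref{CY}) and using that $\rho/\lambda\to0$, we arrive at
\begin{equation}\label{umbilic}
W=o(\kappa).
\end{equation}

We now base the surfaces $\rho^{-1}\Sigma$ at points closest to the origin. By (\ref{apriori}), and since $W\to0$ and $\rho H\to0$, a subsequence converges in $C^1_{loc}$, with bounded curvature, to a plane $\Pi=\{\langle x,\omega\rangle=1\}$. Let $Y$ be a compactly supported tangential vector field on $\Pi$. We transplant $Y$ to the corresponding sheet of $\Sigma$ by scaling and projection. This yields tangential fields $Y^{(n)}$ of bounded length with $\|\nabla Y^{(n)}\|_{L^2(\Sigma)}\leq C$. The Codazzi equations give $\dv\mathring A=\Ric(\nu,\cdot\,)^\top$. Hence,
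\[\Big|\int_\Pi E(\omega,Y)\Big|=\lim_{n\to\infty}\kappa^{-1}\Big|\int_\Sigma\Ric(\nu,Y^{(n)})\Big|\leq C\limsup_{n\to\infty}\kappa^{-1}W=0.\]
We may assume that $\omega=e_3$. By homogeneity, $E_{13}=E_{23}=0$ on $\{x_3>0\}$. Since $E$ is divergence-free, $\partial_3E_{33}=0$, and so $E_{33}=0$ by decay. The remaining equations say that $E_{22}=-E_{11}$ and that $E_{11}-iE_{12}$ is a holomorphic function of $x_1+ix_2$ for each $x_3>0$. This function tends to zero at infinity, so it vanishes. Thus, $E=0$ on $\mathscr{C}(\omega,0)$. This completes the proof of Theorem \ref{thm1}.

\section{Proof of Theorem \ref{thm2}}

Fix $\beta\in(1,2\tau)$. The next lemma uses a solution operator of the type introduced by Y.~Mao and Z.~Tao \cite{MT}.

\begin{lemma}\label{solve}
Let $k$ be a smooth symmetric two-tensor with $R'(k)=0$ and let $\varrho$ be a smooth function, both defined on $\mathbb{R}^3\setminus\{0\}$. Assume that $k=O(|x|^{-\tau})$ and $\varrho=O(|x|^{-2-2\tau})$, with corresponding estimates for all derivatives. Then there is a smooth metric on $\mathbb{R}^3$ such that $R=\varrho$ near infinity and $g=\delta+k+O(|x|^{-\beta})$, with corresponding estimates for four derivatives. If $k$ and $\varrho$ vanish on a cone $\mathscr{C}=\mathscr{C}(\omega,a)$ with $a<\infty$, we can arrange that $g=\delta$ on $\mathscr{C}$.
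\end{lemma}

\textbf{Proof.} Let $C^{l,1/2}_\gamma$ denote the weighted H\"older space on $\mathbb{R}^3$ of decay rate $\gamma$. After rescaling and cutting off near the origin, we may assume that $k\in C^{4,1/2}_\tau$ and $\varrho\in C^{2,1/2}_{2+2\tau}$ are small and that $R'(k)$ has compact support. Choose $\chi\in C^\infty(S)$ and $\varphi\in C_c^\infty(\mathbb{R}^3)$, each with integral $1$. If a cone is given, we take $\chi$ supported in $-\mathscr{C}$ and $\varphi$ supported outside $\mathscr{C}$. The kernel $K_{ij}(z)=\chi(z/|z|)\,z_iz_j\,|z|^{-3}$ satisfies $\partial_jK_{ij}=\chi(z/|z|)\,z_i\,|z|^{-3}$, so $\partial_i\partial_jK_{ij}$ is the Dirac measure. Therefore, the operator
\[\mathscr{S}f=K*f-\frac12\,\tr(K*f)\,\delta\]
satisfies $R'(\mathscr{S}f)=f$. Like the Newtonian kernel, $K$ is homogeneous of degree $-1$ and smooth away from $0$. The usual potential estimates show that $\mathscr{S}$ is bounded from $\{f\in C^{2,1/2}_{2+\beta}:\int f=0\}$ to $C^{4,1/2}_\beta$. Since $\mathscr{C}$ is convex, $\mathscr{S}$ preserves the property of vanishing on $\mathscr{C}$.

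The remainder $\mathscr{N}(\sigma)=R_{\delta+\sigma}-R'(\sigma)$ is a smooth map from a neighborhood of $0$ in $C^{4,1/2}_\tau$ to $C^{2,1/2}_{2+2\tau}$ which vanishes to second order at $0$. Hence, the map
\[\theta\mapsto\mathscr{S}\Big(f-\varphi\int f\Big),\qquad f=\varrho-\mathscr{N}(k+\theta),\]
is a contraction on a small ball in $C^{4,1/2}_\beta$. Its fixed point $\theta$ vanishes on $\mathscr{C}$, if a cone is given. As $\mathscr{S}$ commutes with translations, taking difference quotients shows that $\theta$ is smooth. The metric $\delta+k+\theta$ has the required properties. \\

Suppose first that $a<\infty$. In dimension three, the equation $\Ric'(h)=0$ implies that the linearized curvature tensor vanishes. Hence, $h=\mathscr{L}_Y\delta$ on the simply connected set $\mathscr{C}(\omega,a)$ for a smooth vector field $Y$. By the homogeneity of $h$, the field $D_xY-(1-\tau)\,Y$ is Killing. After subtracting a Killing field from $Y$, we may thus write $Y=Y_0+\log|x|\,e$. Here, $Y_0$ is homogeneous of degree $1-\tau$, and $e$ is a constant vector which is zero unless $\tau=1$. We extend $Y_0$ to a smooth homogeneous field on $\mathbb{R}^3\setminus\{0\}$ and apply Lemma \ref{solve} with $k=h-\mathscr{L}_Y\delta$ and $\varrho=0$. The resulting metric satisfies (\ref{asymptotics}) and is Euclidean on $\mathscr{C}(\omega,a)$. Round spheres in this cone provide the required sequence.

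Suppose now that $a=\infty$, so that $E(\omega)=0$. We will balance a small Ricci tensor along the ray against a thin ridge of scalar curvature. For a constant trace-free symmetric matrix $P$ and a function $\phi$, the tensor
\begin{equation}\label{ansatz}
2\,(\Delta\phi)\,P+\langle P,D^2\phi\rangle\,\delta
\end{equation}
lies in the kernel of $R'$. We choose a tensor $b$ of this form, compactly supported in $\{1/2<|x|<2\}$, such that $\Ric'(b)\neq0$ at $\omega$. By (\ref{example}) below, it suffices that $\phi=|x|^{2-\tau}$ near $\omega$ and $P(\omega,\omega)\neq0$. For $t\in[1/2,2]$, let $\Phi(t)$ be the value of $Q$ on the constant tensor $\Ric'(b)|_{t\omega}$. Then $\Phi(1/2)=\Phi(2)=0$, and $\Phi(1)>0$ by Lemma \ref{rigidity}. Fix $c>0$ such that $\frac{8\pi}{15}\,c\,t^{-2-2\tau}<\max\Phi$ on $[1/2,2]$.

Let $\zeta$ be a smooth nonincreasing function with $\zeta=1$ on $[0,3/4]$ and $\zeta=0$ on $[1,\infty)$. We put $d_n=10^{n^2}$ and $\mu_n=1/n!$, and define
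\begin{align*}
k&=h+\sum_{n\geq1}n^{-1}\,d_n^{-\tau}\,b(x/d_n),\\
\varrho&=c\,|x|^{-2-2\tau}\sum_{n\geq1}n^{-2}\mu_n^2\ \zeta\big(n^2\angle(x,\omega)\big)\ \zeta\big(|x|/(4d_n)\big).
\end{align*}
The metric $g$ given by Lemma \ref{solve} satisfies (\ref{asymptotics}) and (\ref{scalar}).

Let $\lambda_n=\mu_nd_n$, $\varepsilon_n=\mu_n^2\,d_n^{-\tau}$, and
\[U_n=\{p:\ 1/2\leq|p|/d_n\leq2,\ \angle(p,\omega)\leq n^{-2}\}.\]
For $p\in U_n$, we define $\Theta_p$ by (\ref{chart}) with $\lambda=\lambda_n$. Let $\Sigma_p$ be the image under $\Theta_p$ of the graph which Proposition \ref{area} assigns to the metric $\lambda_n^{-2}\Theta_p^*g$. Write $t=|p|/d_n$ and $\zeta_p=\zeta(n^2\angle(p,\omega))$. Since $E(p/d_n)=O(n^{-2})$ and $d_n^{\tau-\beta}=o(n^{-1})$, the curvatures of this metric satisfy
\[\widetilde{\Ric}=n^{-1}\varepsilon_n\,\big(\Ric'(b)|_{t\omega}+o(1)\big),\qquad\tilde R=n^{-2}\varepsilon_n^2\,\big(c\,t^{-2-2\tau}\zeta_p+o(1)\big)\]
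on $B$, uniformly in $p$. Moreover, $\|\tilde R\|_{C^1(B)}=O(\varepsilon_n^2)$. Proposition \ref{area} gives
\[\lambda_n^{-2}\,\text{area}(\Sigma_p)=4\pi-\frac{\varepsilon_n^2}{4n^2}\,\Big(\Phi(t)+\frac{8\pi}{15}\,c\,t^{-2-2\tau}\zeta_p+o(1)\Big).\]
On $\partial U_n$, the expression in parentheses is at most $\max\Phi+o(1)$. At a suitable point on the ray, it exceeds $\max\Phi$ by a fixed amount. Hence, for large $n$, the area of $\Sigma_p$ attains its minimum over $U_n$ at an interior point $p_n$.

The derivative of $\Theta_p$ with respect to $p$ is close to the identity. By the implicit function theorem, every surface smoothly close to $\Sigma_{p_n}$ is the image under some $\Theta_p$, with $p$ near $p_n$, of the graph of a function orthogonal to $\Lambda_1$. If such a surface encloses volume $4\pi\lambda_n^3/3$, its area is at least that of $\Sigma_p$, and hence at least that of $\Sigma_{p_n}$. Therefore, $\Sigma_{p_n}$ is an outlying stable constant mean curvature sphere. Since $\lambda_n\to\infty$ and $d_n/\lambda_n\to\infty$, this proves Theorem \ref{thm2}.

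\section{Proof of Theorem \ref{thm3}}\label{global}

Since $E\neq0$, the mass is positive by the positive mass theorem. Let $\Sigma$ be a connected closed embedded stable constant mean curvature surface with $\rho_\Sigma$ large. If $\Sigma$ encloses the center, it is a sphere by \cite[Proposition 2.1]{CE2}. It is then a leaf by the following theorem from \cite{EK2}: in a complete $C^3$-asymptotically flat three-manifold of rate $\tau>1/2$ with $R\geq0$ and positive mass, every stable constant mean curvature sphere which encloses a sufficiently large ball belongs to the canonical foliation. If there were outlying such surfaces with $\rho_\Sigma\to\infty$, a subsequence would satisfy (\ref{sequence}), and $E$ would have a zero by Theorem \ref{thm1}. This proves the first assertion.

For the second assertion, we use \cite[Theorem 1.10]{CCE}. It states that connected closed stable constant mean curvature surfaces of large area avoid any given compact set, unless $M$ contains a properly embedded totally geodesic flat plane along which $R=0$. Suppose that there is such a plane. The Gauss and Codazzi equations give $\Ric(\nu,\cdot\,)=0$ along it, and its Euclidean second fundamental form is $O(|x|^{-1-\tau})$. Blowing down along a divergent sequence of its points, we obtain an affine plane with normal $\omega$ on which $E(\omega,\cdot\,)=0$ away from the origin. By homogeneity and continuity, $E(\omega,\cdot\,)=0$ on $\omega^\perp\setminus\{0\}$. This contradicts our assumption and completes the proof. \\

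We conclude with examples. Taking $\phi=|x|^{2-\tau}/(2-\tau)$ in (\ref{ansatz}) gives
\[h_P=|x|^{-\tau}\,\big(2\,(3-\tau)\,P-\tau\,|x|^{-2}P(x,x)\,\delta\big).\]
For $|x|=1$ and $e\perp x$, the trace-free tensor $E_P=\Ric'(h_P)$ satisfies
\begin{equation}\label{example}
E_P(x,x)=6\tau\,P(x,x),\qquad E_P(x,e)=2\tau\,(1-\tau)\,P(x,e).
\end{equation}
The trace-free part of its restriction to $x^\perp$ is $-\tau\,(2+2\tau-\tau^2)$ times that of $P$. It follows that $E_P$ has no zeros if $\tau<1$ and $P\neq0$, or if $\tau=1$ and $\det P\neq0$. These formulae also show that the linear map $P\mapsto E_P(x)$ has constant rank at least $3$, and that $P\mapsto E_P(\omega,\cdot\,)|_{\omega^\perp}$ is injective for each $\omega$. Since $x$ and $\omega$ range over a two-sphere, for any given $E$ the tensor $E+E_P$ satisfies both conditions in Theorem \ref{thm3} for almost every $P$. These conditions are therefore dense, and they are clearly open.

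\end{document}
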